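\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\tE}{\tilde{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Koszul duality and the Hochschild cohomology\\
of the category $\Oo$}
\author{Claude}
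\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Hochschild cohomology of the principal block of the
category $\Oo$ for every complex semisimple Lie algebra. The answer is
given in terms of an explicit commutative ring $\cZ$, a version in two
sets of variables of the equivariant cohomology ring of the flag variety.
The Hochschild cohomology of the deformed block vanishes in odd degrees
and is the quotient of $\cZ$ by one set of variables. That of the block
itself has a multiplicative filtration whose associated graded algebra is
the Koszul homology of $\cZ$. In type $A$ the ring $\cZ$ consists of the
sections of the tensor square of the Procesi bundle on the Hilbert scheme.
The proof combines the Koszul and Ringel self-dualities with the Stokes
phenomenon. We also show that a Koszul quasi-hereditary algebra with a
simple preserving duality is always standard Koszul.
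\end{abstract}

\section{Introduction and description of the results}\label{s1}

Let $\mathfrak{g}$ be a complex semisimple Lie algebra of rank $r$ with
$N$ positive roots, $\h$ a Cartan subalgebra, and $W$ the Weyl group.
Denote by $A$ the basic algebra of the principal block of the BGG category
$\Oo$, with its Koszul grading (\cite{So1,BGS}). The deformed principal
block is described by a graded algebra $\tA$, which is free over
$R=\C[\h]$ and has fibre $A$ at the origin. We write $\HH^*(A)$ for the
Hochschild cohomology of $A$ and $\HH^*(\tA)$ for that of $\tA$ relative
to $R$. Both carry a second, {\em internal}, grading.

For a quasi-hereditary algebra, Mazorchuk and Ovsienko constructed in
\cite{MO} a perfect pairing between $\Hom(\Delta(j),\Delta(i))$ and
$\Ext^1(\nabla(i),\nabla(j))$ for adjacent weights $j<i$. Their search for
a version involving distant weights and higher extensions led them to the
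interplay of the Koszul and Ringel dualities. There is one object in which
all the spaces in question meet, namely the spectral sequence
\begin{equation}\label{eq1}
\bigoplus_{j\leq i}\Ext^*(\Delta(j),\Delta(i))\otimes
\Ext^*(\nabla(i),\nabla(j))\ \Longrightarrow\ \HH^*,
\end{equation}
see Section~\ref{s2}. Its limit, the Hochschild cohomology, is preserved
by both dualities up to regrading, and it governs the derivations and the
deformations of the algebra.

For the category $\Oo$ two edges of $\HH^*(A)$ are classical. The center
$\HH^0(A)$ is the coinvariant algebra of $W$ by Soergel \cite{So1}, and
Koszul self-duality gives a second copy of this algebra, formed by the
classes in $\HH^i(A)$ of internal degree $-i$. The relation of these two
copies to deformations is studied in \cite{BLPPW}. As far as we know, the
rest of $\HH^*(A)$ has not been determined in general. The first page of
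\eqref{eq1} is of little help, as it involves all extensions between Verma
modules. It turns out that the limit is much simpler than the first page.

Let $S=\C[\h\times\h]=\C[x,y]$, bigraded by the usual degrees in $x$ and
in $y$, and identify $R$ with $\C[x]$. Define the bigraded $S$-algebra
\begin{displaymath}
\cZ=\Big\{(F_w)\in\prod_{w\in W}S\ :\
F_w-F_{ws_\alpha}\in\big(\alpha(x),\,\alpha(w^{-1}y)\big)
\text{ for all $w$ and all roots $\alpha$}\Big\}.
\end{displaymath}
Its part of $y$-degree zero is the equivariant cohomology ring of the flag
variety. Our main result is the following.

\begin{theorem}\label{t1}
\begin{enumerate}[(1)]
\item\label{t1.1} We have $\HH^i(\tA)=0$ for odd $i$, and there is an
isomorphism of $R$-algebras
\begin{displaymath}
\HH^*(\tA)\cong\cZ/(y)\cZ.
\end{displaymath}
Bidegree $(a,b)$ corresponds to cohomological degree $2b$ and internal
degree $2a-2b$.
\item\label{t1.2} The algebra $\HH^*(A)$ has a multiplicative filtration
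by bigraded subspaces such that
\begin{displaymath}
\operatorname{gr}\HH^*(A)\cong\Tor^S_*(\cZ,\C)
\end{displaymath}
as algebras. The part of $\Tor_p^S(\cZ,\C)$ of bidegree $(a,b)$ has
cohomological degree $2b-p$ and internal degree $2a-2b$.
\end{enumerate}
\end{theorem}

Thus the bigraded dimensions of $\HH^*(A)$ are given by the graded Betti
numbers of $\cZ$. No Kazhdan--Lusztig polynomials enter. By \cite{So1} the
theorem applies to every regular block, with $W$ replaced by the integral
Weyl group. For $\mathfrak{sl}_n$ we restate it in terms of the Hilbert
scheme of points in the plane (Corollary~\ref{c2}). We do not treat
singular blocks, and we do not decide whether the filtration in
\eqref{t1.2} splits multiplicatively.

The proof has three steps. In Section~\ref{s3} we deform $A$ and its
Koszul dual simultaneously and show that Theorem~\ref{t1}\eqref{t1.1}
follows from the vanishing in odd degrees. The idea of adding a second set
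of variables and then using parity is due to Gorsky and Hogancamp
\cite{GH}, who applied it to link homology. In Section~\ref{s4} we
identify Hochschild cohomology with the homology of a smooth affine
variety $X$, using tilting sheaves and the geometric form of Ringel
duality from \cite{BBM}. This is a trace formula of a known kind, compare
\cite{BN}. In Section~\ref{s5} we prove the vanishing, and the degeneration
needed for Theorem~\ref{t1}\eqref{t1.2}. For this we give an infinite
covering of $X$, up to homotopy, a new algebraic structure as a moduli
space of irregular connections, using Boalch's classification \cite{Bo}.
Closely related moduli spaces are compared with affine Springer fibres in
\cite{BBMY}, and a relation between such fibres and varieties like $X$ is
conjectured in \cite{Tr}. Versions of $\cZ$ occur in the homology of
affine Springer fibres, see \cite{GKM,BL}.

The filtration which produces \eqref{eq1} also gives a general result on
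Koszulity. The theory of \cite{ADL,MO} requires an algebra to be {\em
standard Koszul}, meaning that its standard modules have linear projective
resolutions and its costandard modules have linear injective
coresolutions. This implies Koszulity by \cite{ADL}. In Section~\ref{s2} we
prove the converse for algebras with duality.

\begin{theorem}\label{t2}
A Koszul quasi-hereditary algebra with a simple preserving duality is
standard Koszul.
\end{theorem}

Theorem~\ref{t2} holds over any algebraically closed field, and it is not
used in the proof of Theorem~\ref{t1}.

We denote by $\ext$ the extensions of graded modules and by
$M\langle l\rangle$ the shift with $M\langle l\rangle_i=M_{i+l}$. The
length function on $W$ is $\ell$ and the Bruhat order is $\leq$. We
identify $\h$ with $\h^*$ by the Killing form. Homology of spaces has
complex coefficients unless others are indicated.

\section{The regular bimodule of a quasi-hereditary algebra}\label{s2}

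Let $C$ be a basic quasi-hereditary algebra over an algebraically closed
field $\Bbbk$, with weights $1<\dots<n$. The ideals
$J_i=C(e_i+\dots+e_n)C$ filter the regular bimodule, and
\begin{displaymath}
J_i/J_{i+1}\cong\Delta(i)\otimes_{\Bbbk}\nabla(i)^*.
\end{displaymath}
Filtering both arguments of $\Ext^*_{C\text{-}C}(C,C)$ gives \eqref{eq1}.
We remark that the class of the extension $J_{i-1}/J_{i+1}$ lies in the
sum of
$\Hom(\Delta(i-1),\Delta(i))\otimes\Ext^1(\nabla(i),\nabla(i-1))$
and the similar product with $\Hom$ and $\Ext^1$ interchanged. These are
the two pairs of spaces which are put in duality in \cite{MO}.

For $C$-modules $M$ and $M'$ we have
$\Ext^*_C(M,M')=\Ext^*_{C\text{-}C}(C,\Hom_{\Bbbk}(M,M'))$. Filtering the
first argument gives the familiar spectral sequence (compare \cite{CPS})
\begin{equation}\label{eq2}
\bigoplus_i\Ext_C^*(M,\nabla(i))\otimes\Ext_C^*(\Delta(i),M')
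\ \Longrightarrow\ \Ext_C^*(M,M').
\end{equation}
Its differentials strictly decrease $i$. If $C$, $M$ and $M'$ are graded,
they preserve the internal degree. We call $l-k$ the {\em defect} of
$\ext^k(M,M'\langle -l\rangle)$, so the differentials decrease the defect
by one. The next statement is a graded counterpart of the doubling formula
for homological dimensions in \cite{MO2}.

\begin{proposition}\label{p1}
Assume that $C$ is positively graded and has a graded anti-automorphism
fixing all $e_i$. Let $L$ be a simple module in degree zero, and let $m$
be the largest defect occurring in the spaces $\Ext^*_C(\Delta(i),L)$.
Then the largest defect occurring in $\Ext^*_C(L,L)$ is $2m$.
\end{proposition}

\begin{proof}
Put $V_i=\Ext^*_C(\Delta(i),L)$. The duality gives a bigraded isomorphism
$V_i\cong\Ext^*_C(L,\nabla(i))$. Hence for $M=M'=L$ the first page of
\eqref{eq2} is $\bigoplus_iV_i\otimes V_i$, and all defects in it are at
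most $2m$. Choose the smallest $i$ such that $m$ occurs in $V_i$, and
consider the non-zero part of $V_i\otimes V_i$ of defect $2m$. No
differential arrives there, as the defect $2m+1$ does not occur. A
differential leaving it lands in defect $2m-1$ at an index $j<i$. But all
defects in $V_j\otimes V_j$ are at most $2m-2$. So this part survives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
We may assume that the algebra $C$ is basic. The duality comes from an
anti-automorphism which is trivial on $C/\operatorname{Rad}(C)$. A Koszul
algebra coincides with its associated graded for the radical filtration,
so we get a graded anti-automorphism fixing all $e_i$. By Koszulity,
$\Ext^*_C(L,L)$ has defect zero for every simple $L$. By
Proposition~\ref{p1}, no positive defect occurs in $\Ext^*_C(\Delta(i),L)$.
No negative defect occurs either, since the grading is positive. Hence the
minimal projective resolution of $\Delta(i)$ is linear. The duality gives
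the statement for $\nabla(i)$.
\end{proof}

\section{A two-sided deformation of the Koszul complex}\label{s3}

We return to the category $\Oo$. In this section linear functions have
degree $2$ when they are regarded as elements of $\tA$. Let $\mathsf{B}_w$,
$w\in W$, be the indecomposable Soergel bimodules over $R$. Then
$\tA=\End(\bigoplus_w\mathsf{B}_w)$, which we consider as an algebra over
the right copy of $R$. Denote by $e_w$ the projection to $\mathsf{B}_w$,
by $R_w$ the bimodule of functions on the graph $\{(wx,x):x\in\h\}$, and
put $\tilde\Delta(w)=\Hom(R_w,\bigoplus_u\mathsf{B}_u)$. We use the
following facts from \cite{So1,So2,BGS}.

\begin{enumerate}[(S1)]
\item The algebra $\tA$ is graded free of finite rank over $R$, and
$\tA\otimes_R\C=A$. All degrees in $e_u\tA e_v$ have the parity of
$\ell(u)+\ell(v)$. The quiver of $A$ is connected.
\item The left copy of $R$ is central in $\tA$ and maps onto the center
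of $A$.
\item The $R$-module $e_u\tilde\Delta(w)$ is zero unless $u\geq w$, and is
free of rank one if $u=w$. An element $f$ of the left copy of $R$ acts on
$\tilde\Delta(w)$ as $f(wx)$.
\item Let $\p\subset R$ be a prime of height at most one. If $\p$ contains
no root, then the indecomposable summands of
$\bigoplus_u(\mathsf{B}_u)_\p$ are the $(R_w)_\p$. If $\p=(\alpha)$, there
are two of them for each pair $w<ws_\alpha$, namely the localizations of
$R_w$ and of the ring of functions on the union of the graphs of $w$ and
$ws_\alpha$.
\item The algebra $A$ is Koszul and has a graded anti-automorphism fixing
all $e_w$. It is isomorphic to its quadratic dual, with $e_w$
corresponding to $e_{w^{-1}w_0}$.
\end{enumerate}

Let $K_2\subset A_1\otimes_{A_0}A_1$ be the space of relations of $A$. Put
$K_0=A_0$, $K_1=A_1$ and
\begin{displaymath}
K_i=\bigcap_jA_1^{\otimes j}\otimes K_2\otimes A_1^{\otimes(i-j-2)},
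\end{displaymath}
with tensor products over $A_0$. We normalize the quadratic dual $E$ by
$e_uE_ie_v=(e_uK_ie_v)^*$, the product being dual to the inclusions
$K_{i+j}\subset K_i\otimes_{A_0}K_j$.

For two algebras $C$ and $C'$, each with a complete set of orthogonal
idempotents $e_w$, define the algebra
\begin{displaymath}
C\circ C'=\bigoplus_{u,v\in W}e_uCe_v\otimes_{\C}e_uC'e_v.
\end{displaymath}
We give the $(u,v)$-summand the parity of $\ell(u)+\ell(v)$ and denote
supercommutators by square brackets. For $z$ and $z'$ commuting with the
idempotents we write $z\circ z'=\sum_wze_w\otimes z'e_w$. This element is
central if $z$ and $z'$ are central. Finally, let
\begin{displaymath}
\Omega=\sum_c c\otimes c^*\in A_1\circ E_1
\end{displaymath}
be the canonical element, where $c$ runs over the arrows of the quiver.
In $A\circ E$ we have $\Omega^2=0$. As $\tA_1=A_1$, the element $\Omega$
also belongs to $\tA\circ E$. The following lemma is standard, see
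\cite{Ne} for the undeformed case.

\begin{lemma}\label{l1}
The cohomology algebras of $A\circ E$ and $\tA\circ E$ with respect to
$[\Omega,-]$ are $\HH^*(A)$ and $\HH^*(\tA)$. The summand
$\tA_m\circ E_i$ has cohomological degree $i$ and internal degree $m-i$.
\end{lemma}

\begin{proof}
Consider the normalized bar resolution of $\tA$ relative to
$A_0\otimes R$. The multiplication of $\tA$ maps $K_2$ into $A_0\otimes R$.
Hence the inner terms of the bar differential vanish on $K_i$, and the
bimodules generated by the $K_i$ form a subcomplex. It consists of graded
free $R$-modules and reduces to the Koszul bimodule resolution of $A$. So
it is a projective resolution of $\tA$. Restriction of cochains is
therefore a quasi-isomorphism onto
$\bigoplus_i\Hom_{A_0\text{-}A_0}(K_i,\tA)=\tA\circ E$. It turns the cup
product into the product of $\tA\circ E$, and the two outer terms of the
Hochschild differential into $[\Omega,-]$. The same applies to $A$.
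\end{proof}

Now we deform $E$ as well. Let $\tE$ be a second copy of $\tA$, in which
$e_{w^{-1}w_0}$ is renamed $e_w$ and the variable $x$ is replaced by
$w_0y$. By (S5), this is a deformation of $E$ over $\C[y]$. By (S3), it
has modules $\tilde\Delta^!(w)$ such that $e_u\tilde\Delta^!(w)$ is zero
unless $u\leq w$, and is free of rank one for $u=w$. An element $f$ of the
left polynomial ring acts on $\tilde\Delta^!(w)$ as $f(w^{-1}y)$. Put
\begin{displaymath}
\cM=\tA\circ\tE.
\end{displaymath}
This is a bigraded algebra, free of finite rank over $S$. By (S1), the
parity of a homogeneous element is the parity of either of its degrees.

\begin{lemma}\label{l2}
The element $\Omega^2$ is central in $\cM$.
\end{lemma}

\begin{proof}
Let $x_i$ and $y_i$ be linear coordinates. The image of $\Omega^2$ in
$\tA\circ E$ has the form $\sum_ix_i\circ\varphi_i$ with
$\varphi_i\in\bigoplus_we_wE_2e_w$. It commutes with $\Omega$, so
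$\sum_{i,c}x_ic\otimes(c^*\varphi_i-\varphi_ic^*)=0$. The elements $x_ic$
are linearly independent and the $c^*$ generate $E$ over $E_0$. Hence each
$\varphi_i$ is central. By (S2) it lifts to a central
$\tilde\varphi_i\in\tE_2$. In the same way, the image of $\Omega^2$ in
$A\circ\tE$ is $\sum_i\psi_i\circ y_i$, where $\psi_i$ lifts to a central
$\tilde\psi_i\in\tA_2$. The element
\begin{displaymath}
\Omega^2-\sum_ix_i\circ\tilde\varphi_i-\sum_i\tilde\psi_i\circ y_i
\in\tA_2\circ\tE_2
\end{displaymath}
vanishes both modulo $(x)$ and modulo $(y)$. So it equals
$\sum_wq_w(x,y)\,e_w\otimes e_w$ for some bilinear forms $q_w$. It commutes
with $\Omega$, whence $q_u=q_v$ whenever an arrow joins $u$ and $v$. The
quiver is connected, so all $q_w$ coincide, and the claim follows.
\end{proof}

Thus $[\Omega,-]$ is a differential on $\cM$. Denote by $H$ its cohomology
algebra. For each $w$ the $\cM$-module
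$\bigoplus_ue_u\tilde\Delta(w)\otimes e_u\tilde\Delta^!(w)$ has only the
summand $u=w$, and so is free of rank one over $S$. It defines a
homomorphism $\cM\to S$ which annihilates $\Omega$, and hence all
coboundaries. We obtain a homomorphism of $S$-algebras
\begin{displaymath}
\ev:H\to\prod_{w\in W}S.
\end{displaymath}
It sends classes from $\tA_{2a}\circ\tE_{2b}$ to bidegree $(a,b)$. Its
image contains the tuples $(f(w^{-1}y))_w$, $f\in\C[\h]$, which come from
central elements of $\tE$.

\begin{proposition}\label{p2}
Assume that $\HH^i(\tA)=0$ for all odd $i$. Then $\ev$ is an isomorphism
from $H$ onto $\cZ$, the ring $\cZ$ is free over $\C[x]$ and over $\C[y]$,
and $\HH^*(\tA)\cong\cZ/(y)\cZ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l1}, the complex $\cM/(y)=\tA\circ E$ has no odd cohomology.
Suppose that $\cM/(y_1,\dots,y_j)$ has none. By the long exact sequence,
$y_j$ acts surjectively on the odd cohomology of
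$\cM/(y_1,\dots,y_{j-1})$ and injectively on the even cohomology. The odd
cohomology then vanishes by the graded Nakayama lemma. By descending
induction, $H$ is even, the $y_j$ form a regular sequence on $H$, and
\begin{equation}\label{eq3}
H/(y)H=\HH^*(\tA).
\end{equation}
In particular, $H$ is free over $\C[y]$. Next, Lemma~\ref{l1} with the
roles of $A$ and $E$ exchanged shows that $\cM/(x)=A\circ\tE$ computes
$\HH^*(\tE)\cong\HH^*(\tA)$. So the same argument proves that $H$ is free
over $R=\C[x]$.

We now localize at a prime $\p\subset R$ of height at most one. Hochschild
cohomology commutes with this localization and is Morita invariant. Write
$H^{(b)}$ and $\cZ^{(b)}$ for the parts of $y$-degree $b$. Note that
$H^{(0)}$ is the center of $\tA$, on which $\ev$ is given by the action on
the modules $\tilde\Delta(w)$.

If $\p$ contains no root, then $\tA_\p$ is Morita equivalent to
$\prod_wR_\p$ by (S4). By \eqref{eq3}, the free $\C[y]$-module $H_\p$ is
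generated by $H^{(0)}_\p=\prod_wR_\p$. Hence $\ev$ identifies $H_\p$ with
$\prod_wS_\p=\cZ_\p$. Taking $\p=0$ shows that $\ev$ is injective, and from
now on we regard it as an inclusion.

Let $\p=(\alpha)$. By (S4), the algebra $\tA_\p$ is Morita equivalent to a
product, over the pairs $\{w,ws_\alpha\}$, of copies of the following
$R_\p$-algebra. Its quiver has two vertices $e,e'$ and two opposite arrows
$c,c'$, and its only relation is $cc'=\alpha e$. The complex of
Lemma~\ref{l1} for this algebra is
\begin{displaymath}
R_\p e\oplus R_\p e'\oplus R_\p c'c\longrightarrow R_\p^2
\longrightarrow R_\p.
\end{displaymath}
The image of the first map is generated by $(1,-1)$, and the second map is
$(f,f')\mapsto\alpha(f+f')$. Thus $\HH^0$ is the ring of pairs of elements
of $R_\p$ which are congruent modulo $\alpha$, $\HH^2$ is $R_\p/(\alpha)$,
and all other groups vanish. By \eqref{eq3} we conclude that
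\begin{itemize}
\item $H_\p^{(0)}=\cZ_\p^{(0)}$;
\item $H_\p^{(1)}/yH_\p^{(0)}$ has length $|W|/2$, where $yH_\p^{(0)}$
means $\sum_iy_iH_\p^{(0)}$;
\item $H_\p$ is generated over $\C[y]$ by $H_\p^{(0)}$ and $H_\p^{(1)}$.
\end{itemize}
On the other hand, $\cZ_\p$ is the product over the same pairs of the
rings
\begin{displaymath}
\{(F,F')\in S_\p^2:\ F-F'\in(\alpha(x),\alpha(w^{-1}y))\}.
\end{displaymath}
As an $S_\p$-algebra it is generated by $\cZ_\p^{(0)}$ and the tuples
$(f(w^{-1}y))_w$. Hence $\cZ_\p\subset H_\p$. Moreover,
$\cZ_\p^{(1)}/y\cZ_\p^{(0)}$ has length $|W|/2$, since each pair
contributes a copy of $R_\p/(\alpha)$ generated by $(0,\alpha(w^{-1}y))$.
Comparing lengths we get $\cZ_\p^{(1)}=H_\p^{(1)}$, and therefore
$\cZ_\p=H_\p$.

Being free over $R$, the module $H$ is the intersection of its
localizations at the primes of height one. The same is true for $\cZ$,
because $\prod_wS$ is free over $R$ and each
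$S/(\alpha(x),\alpha(w^{-1}y))$ embeds into its localization at
$(\alpha)$. Hence $H=\cZ$.
\end{proof}

\section{A topological model for Hochschild cohomology}\label{s4}

Let $G$ be a connected algebraic group with Lie algebra $\mathfrak{g}$,
$T$ the torus with Lie algebra $\h$, and $B=TU$, $B^-=TU^-$ opposite Borel
subgroups. Let $G_0=U^-TU$ be the big cell and $\delta:G_0\to T$ the
projection. Consider the smooth affine variety
\begin{displaymath}
X=\{(u,gT)\in U\times G/T:\ g^{-1}ug\in G_0\}
\end{displaymath}
of dimension $3N$. It maps to $T$ by $(u,gT)\mapsto\delta(g^{-1}ug)$. Let
$\tilde X\to X$ be the pullback of the covering $\h\to T$,
$\lambda\mapsto e^{2\pi i\lambda}$. Its group of deck transformations is
the cocharacter lattice $\Lambda\subset\h$. The exponential identifies the
completion of $\C[\Lambda]$ at the augmentation ideal with the completion
$\hat R$ of $R$ at the origin.

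\begin{proposition}\label{p3}
For every $i$ we have
\begin{displaymath}
\HH^i(A)\cong H_{2N-i}(X),\qquad
\HH^i(\tA)\otimes_R\hat R\cong
H_{2N-i}(\tilde X)\otimes_{\C[\Lambda]}\hat R.
\end{displaymath}
The second isomorphism is $\hat R$-linear, for a suitable choice of the
sign of the action of $\Lambda$.
\end{proposition}

To treat both cases together, let $k$ be $\C$ or $\hat R$, and put
$A_k=\tA\otimes_Rk$. Given a $T$-torsor over a variety, a {\em twisted
sheaf} is a sheaf of $k$-modules on the torsor which is locally constant
along the fibres, with monodromy given by $\Lambda\to k^\times$. A section
of the torsor identifies twisted sheaves with ordinary sheaves on the
base, so the usual operations of \cite{KS} are available.

On $G/B$ we use the torsor $G/U$, on $G/B^-$ the inverse of the torsor
$G/U^-$, and on $G/B\times G/B^-$ their contracted product. Denote by
$D^+$, $D^-$ and $D$ the corresponding bounded derived categories of
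twisted complexes, constructible with respect to the orbits of $U$, $U$
and $U\times U$. Let
\begin{displaymath}
j:O=G/T\hookrightarrow G/B\times G/B^-
\end{displaymath}
be the open $G$-orbit, and $p_\pm$ its two projections. Over $O$ the
product torsor has a canonical $G$-invariant section, so twisted sheaves
on $O$ are ordinary sheaves. We need two known facts.

\begin{enumerate}[(T1)]
\item The sum $P$ of the indecomposable tilting sheaves generates $D^+$.
It has no self-extensions in non-zero degrees, and $\End(P)\cong A_k$ as
a $k$-algebra.
\item The long intertwining functor $p_{+!}p_-^*$ is an equivalence.
Composing it with Verdier duality $\mathbb{D}$ gives a contravariant
equivalence $\Phi=p_{+!}p_-^*\mathbb{D}$ from $D^-$ to $D^+$.
\end{enumerate}
For $k=\C$ see \cite{BBM}, and for $k=\hat R$ see \cite{BY,BR}. The last
two papers record an object $F$ as the pro-object
$(F\otimes^L\hat R/\mathfrak{m}^n)_n$ of monodromic complexes on $G/U$,
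where $\mathfrak{m}$ is the maximal ideal. This gives the same category:
the passage preserves the standard objects, the costandard objects and the
morphisms from the former to shifts of the latter, and both families
generate.

\begin{lemma}\label{l3}
For $F\in D$ we have $R\Gamma(O,j^*F)\cong R\Gamma_c(O,j^*F)[2N]$.
\end{lemma}

\begin{proof}
Let $G_c\subset G$ be a maximal compact subgroup such that $T_c=G_c\cap T$
is a maximal torus in it. Let $F'$ be the pullback of $j^*F$ along
$G/T_c\to G/T$, which is an oriented bundle with fibre $\mathbb{R}^r$.
Then $R\Gamma(F')=R\Gamma(j^*F)$ and $R\Gamma_c(F')=R\Gamma_c(j^*F)[-r]$.
The Iwasawa decomposition gives $G/T_c=B_{>0}\times G_c/T_c$, where
$B_{>0}\subset B$ is a subgroup homeomorphic to $\mathbb{R}^{r+2N}$. Each
$B$-orbit in $O$ lies in one $U\times U$-orbit. Hence the cohomology
sheaves of $F'$ are locally constant along $B_{>0}$, and $F'$ is a
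pullback from the compact space $G_c/T_c$, see \cite[Section~2.7]{KS}.
It follows that $R\Gamma_c(F')=R\Gamma(F')[-r-2N]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p3}]
Let $\operatorname{act}$ and $\operatorname{pr}$ be the maps from
$U\times G/B\times G/B^-$ to $G/B\times G/B^-$ given by the action of $U$
on $G/B$ and by projection. Put
\begin{displaymath}
\mathcal{K}=\operatorname{act}_!\operatorname{pr}^!j_!k.
\end{displaymath}
Up to the shift $[2N]$, this is the direct image with compact supports of
the constant sheaf along the map $(u,gT)\mapsto(ugB,gB^-)$ from
$U\times O$. This map is equivariant for the action
$(u_1,u_2)(u,gT)=(u_1uu_2^{-1},u_2gT)$ of $U\times U$. Hence
$\mathcal{K}\in D$. For $F\in D$ we have
$\operatorname{act}^!F\cong\operatorname{pr}^!F$, and
$\operatorname{pr}^!$ is fully faithful, because $U$ is contractible. By
adjunction,
\begin{equation}\label{eq4}
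\RHom(\mathcal{K},F)\cong R\Gamma(O,j^*F),\qquad F\in D.
\end{equation}
We compute the self-extensions of $\mathcal{K}$ in two ways.

For $F^\pm\in D^\pm$ the standard isomorphism
$j^*(F^+\boxtimes F^-)\cong
R\mathcal{H}om(p_-^*\mathbb{D}F^-,p_+^!F^+)$
and \eqref{eq4} give a functorial isomorphism
\begin{equation}\label{eq5}
\RHom(\mathcal{K},F^+\boxtimes F^-)\cong\RHom(\Phi F^-,F^+).
\end{equation}
Let $Q=\Phi^{-1}P$. By (T1), (T2) and the K\"unneth formula, $P\boxtimes Q$
has no self-extensions in non-zero degrees, and its endomorphism algebra
is $A_k\otimes_kA_k^{\mathrm{opp}}$. It generates $D$, since the external
products of standard objects do. Hence $\RHom(-,P\boxtimes Q)$ is a fully
faithful contravariant functor from $D$ to the derived category of modules
over this algebra. By \eqref{eq5}, it sends $\mathcal{K}$ to the regular
bimodule $\End(P)$. Therefore
$\Ext^*(\mathcal{K},\mathcal{K})$ is the Hochschild cohomology of $A_k$
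over $k$. This is $\HH^*(A)$ for $k=\C$ and $\HH^*(\tA)\otimes_R\hat R$ for
$k=\hat R$.

On the other hand, $(ugB,gB^-)$ lies in $O$ exactly when $(u,gT)\in X$. In
this case write $g^{-1}ug=u_-tu_+$ and $g'=gu_-$. Then $ugU=g'tU$ and
$gU^-=g'U^-$. So the two trivializations of our torsor over $X$ differ by
$t=\delta(g^{-1}ug)$. Let $\mathcal{L}$ be the resulting local system of
free $k$-modules of rank one on $X$. It is associated with the covering
$\tilde X$ and the homomorphism $\Lambda\to k^\times$, up to the sign of
the action. Now \eqref{eq4}, Lemma~\ref{l3} and base change give
\begin{displaymath}
\RHom(\mathcal{K},\mathcal{K})\cong R\Gamma_c(O,j^*\mathcal{K})[2N]
\cong R\Gamma_c(X,\mathcal{L})[4N].
\end{displaymath}
By Poincar\'e duality,
$H_c^{i+4N}(X,\mathcal{L})\cong H_{2N-i}(X,\mathcal{L})$. It remains to use
that $\hat R$ is flat over $\C[\Lambda]$.
\end{proof}

\section{Connections on the projective line}\label{s5}

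The aim of this section is the following statement.

\begin{proposition}\label{p4}
We have $H_q(\tilde X)=0$ for odd $q$, and the spectral sequence
\begin{equation}\label{eq6}
E^2_{p,q}=\Tor_p^{\C[\Lambda]}(H_q(\tilde X),\C)
\ \Longrightarrow\ H_{p+q}(X)
\end{equation}
of the covering degenerates at the second page.
\end{proposition}

We first replace $\tilde X$ by a more convenient space. Consider the
complex manifold
\begin{displaymath}
Y=\{(v,\lambda,\eta)\in G_0\times\h\times G/U:\
\delta(v)=e^{2\pi i\lambda},\ v\eta=\eta\}
\end{displaymath}
of dimension $2N+r$. The lattice $\Lambda$ acts by translating $\lambda$,
and $t\in T$ sends $(v,\lambda,\eta)$ to $(t^{-1}vt,\lambda,t^{-1}\eta)$.
The triples $(u,g,\lambda)$ with $(u,gT,\lambda)\in\tilde X$ form a
$T$-torsor over $\tilde X$. The map
$(u,g,\lambda)\mapsto(g^{-1}ug,\lambda,g^{-1}U)$ makes the same space a
$T\times\Lambda$-equivariant $U$-torsor over $Y$. Hence, compatibly with
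$\Lambda$, the space $\tilde X$ is homotopy equivalent to the Borel
construction of $Y$ with respect to $T$. In particular,
$H_*(\tilde X)=H_*^T(Y)$.

Fix a regular element $a\in\h$. Let $\cD$ be the stack of quadruples
$(\cE,\epsilon,\xi,\nabla)$, where
\begin{itemize}
\item $\cE$ is a $G$-bundle on $\mathbb{P}^1$, $\epsilon$ is a point of
its fibre $\cE_0$, and $\xi\in\cE_\infty/U$;
\item $\nabla$ is a connection on $\cE$ over $\C^\times$;
\item at $0$ it has a pole of order two, whose leading term in the frame
$\epsilon$ is that of $d-az^{-2}dz$;
\item at $\infty$ it has at most a simple pole, with residue in the Lie
algebra $\mathfrak{u}_\xi$ of the stabilizer of $\xi$.
\end{itemize}
This is an algebraic stack, of finite type over the stack of $G$-bundles.
The torus $T$ acts on it by changing $\epsilon$. We recall the local
classification of such connections.

At $0$ we use \cite[Section~2]{Bo}. There is a unique formal
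trivialization extending $\epsilon$ in which
\begin{equation}\label{eq7}
\nabla=d-(az^{-2}+\lambda z^{-1})\,dz,\qquad\lambda\in\h.
\end{equation}
Its Taylor coefficients and $\lambda$ depend algebraically on $\nabla$.
Fix an initial sector and a branch of the logarithm. Summation of the
formal solution $z^\lambda e^{-a/z}$ gives a canonical horizontal section
$\Psi$ on the sector, which depends holomorphically on parameters. Its
monodromy is $v=S_-S_+e^{2\pi i\lambda}$, where the Stokes multipliers
$S_\pm$ lie in opposite maximal unipotent subgroups normalized by $T$.
Replacing $a$ by a $W$-conjugate, we assume that $S_+\in U$ and
$S_-\in U^-$. The classification theorem says that $(S_-,S_+,\lambda)$
defines a bijection from the isomorphism classes of framed germs onto
$U^-\times U\times\h$. Equivalently, these germs are classified by the
pairs $(v,\lambda)\in G_0\times\h$ with $\delta(v)=e^{2\pi i\lambda}$.

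At $\infty$ the residue is nilpotent. So a unique holomorphic gauge
transformation equal to $1$ at $\infty$ makes the connection form a
constant multiple of $dz/z$, and it depends holomorphically on parameters.
Consequently, a germ at $\infty$ together with $\xi$ is the same as a
$G$-local system on a punctured disc with a horizontal reduction to $U$.
Continuing $\Psi$ along a ray, we write this reduction as $\Psi\eta$ with
$\eta\in G/U$. Then $v\eta=\eta$.

\begin{lemma}\label{l4}
The stack $\cD$ is a smooth algebraic space. The data $(v,\lambda,\eta)$
define a $T$-equivariant isomorphism of complex manifolds
$\cD(\C)\cong Y$. The resulting action of $\Lambda$ on $\cD$ is algebraic.
\end{lemma}

\begin{proof}
An automorphism of a quadruple fixes $\Psi$ and so is trivial. Hence $\cD$
is an algebraic space. Its deformations are controlled by the complex of
sheaves $\nabla:\mathcal{A}\to\mathcal{A}'$. Here
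$\mathcal{A}\subset\ad\cE$ consists of the sections which vanish at $0$
and lie in $\mathfrak{u}_\xi$ at $\infty$, and
$\mathcal{A}'\subset\ad\cE\otimes\Omega^1_{\mathbb{P}^1}(0+\infty)$
consists of the forms whose residue at $\infty$ lies in
$\mathfrak{u}_\xi$. By \eqref{eq7}, a formal horizontal section of
$\ad\cE$ at $0$ is a constant in $\h$, so it is zero if it vanishes at
$0$. Both $\mathbb{H}^0$ and the Serre dual of $\mathbb{H}^2$ consist of
horizontal sections vanishing at $0$. Hence both are zero, and $\cD$ is
smooth of dimension
\begin{displaymath}
\chi(\mathcal{A}')-\chi(\mathcal{A})=N+(N+r)=\dim Y.
\end{displaymath}

A holomorphic quadruple is glued from its two germs and a local system on
$\C^\times$, and it is algebraic by GAGA. So the local classifications
show that $\cD(\C)\to Y$ is bijective and holomorphic. It is equivariant,
since replacing $\epsilon$ by $\epsilon t$ replaces $\Psi$ by $\Psi t$.

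Suppose that two holomorphic families over a reduced base have the same
image in $Y$. Their fibrewise isomorphisms match the sections $\Psi$. So
they depend holomorphically on the parameter over $\C^\times$, and then
also at the poles by Cauchy's formula. Hence, for an \'etale chart
$V\to\cD$, the reduced analytic space $V\times_YV$ coincides with
$V\times_\cD V$, in which the diagonal is open. Thus $V\to Y$ is locally
injective. A locally injective holomorphic map between manifolds of equal
dimension is a local isomorphism. This proves that $\cD(\C)\cong Y$.

Finally, for $\mu\in\Lambda$ we reglue $\cE$ at $0$ by $z^{-\mu}$, using
the formal trivialization \eqref{eq7}. This is an algebraic operation. It
replaces $\lambda$ by $\lambda+\mu$ and changes neither the data away from
$0$ nor the section $\Psi$. So it is the action of $\mu$ on $Y$.
\end{proof}

The space $\cD$ is only locally of finite type. Its equivariant homology
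is the direct limit of that of its $T$-stable open subspaces of finite
type, and is thus a direct limit of mixed Hodge structures (\cite{De}).

\beg{lemma}\label{l5}
The space $H_q^T(\cD)$ is zero for odd $q$ and is pure of weight $-q$ for
even $q$.
\end{lemma}

\begin{proof}
Send a quadruple to the bundle $\cE$ with the $B$-reductions at $0$ and
$\infty$ induced by $\epsilon$ and $\xi$. The stack of bundles with two
such reductions is described by the Birkhoff decomposition, see
\cite[Section~1]{HNY}. It is an increasing union of open substacks with
finitely many points. Each point $\omega$ is induced from a $T$-bundle.
Its automorphism group is $T\ltimes N_\omega$, where $N_\omega$ is
connected and unipotent. The group $T$ acts simply transitively, and
$N_\omega$ acts trivially, on the set of those $\xi$ which lift the given
reduction at $\infty$.

Let $\cD_\omega\subset\cD$ be the locally closed preimage of $\omega$. We
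describe the quotient stack $[\cD_\omega/T]$. The centralizer of $a$ is
$T$, so the class $\epsilon T$ is determined by the leading coefficient of
$\nabla$. It induces the given reduction at $0$ exactly when this
coefficient, written in a fixed frame compatible with the reduction, lies
in
\begin{displaymath}
\operatorname{Ad}(B)a=a+\operatorname{Lie}U.
\end{displaymath}
Use the torus in the automorphism group to fix $\xi$. We get
$[\cD_\omega/T]=[C_\omega/N_\omega]$, where $C_\omega$ is the scheme of
connections on a fixed bundle, with the prescribed orders of poles, with
leading coefficient in $a+\operatorname{Lie}U$ and with residue in
$\mathfrak{u}_\xi$. All these conditions are affine-linear. Hence
$C_\omega$ is empty or is an affine space. In the second case $\cD_\omega$
is smooth and $H_T^*(\cD_\omega)=\C$.

Let $I$ be a finite open set of points, $\cD_I$ its preimage, and
$\omega\in I$ a closed point. If $\cD_\omega$ is non-empty of codimension
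$c$, we have the Gysin sequence
\begin{displaymath}
H_T^{q-2c}(\cD_\omega)(-c)\to H_T^q(\cD_I)\to
H_T^q(\cD_{I\setminus\{\omega\}}).
\end{displaymath}
By induction on $|I|$, the middle term is zero for odd $q$ and pure of
weight $q$ for even $q$. Now dualize and pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p4}]
Since $H_*(\tilde X)=H_*^T(\cD)$, the first claim follows from
Lemma~\ref{l5}. The sequence \eqref{eq6} is the spectral sequence for the
$T$-equivariant homology of the bar construction, whose space of
$p$-simplices is $\Lambda^p\times\cD$. By Lemma~\ref{l4}, its face maps
are algebraic. Forgetting degeneracies, we can write it as a filtered
union of open $T$-stable semi-simplicial subspaces with finitely many
non-empty terms, all of finite type. For each of these the spectral
sequence is one of mixed Hodge structures, see \cite[Section~8.3]{De}.
(As usual, algebraic spaces and their quotients by $T$ are represented
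here by simplicial schemes.) Hence the differentials in \eqref{eq6}
respect weights. By Lemma~\ref{l5}, the term $E^1_{p,q}$ is pure of weight
$-q$. For $s\geq 2$ the differential $E^s_{p,q}\to E^s_{p-s,q+s-1}$
connects different weights, and therefore vanishes.
\end{proof}

We remark that these weights come from $\cD$ and not from the algebraic
structure of $X$. The comparison between the two is transcendental.

\section{The Hochschild cohomology of the category $\Oo$}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $i$ be odd. By Propositions~\ref{p3} and \ref{p4}, the completion of
$\HH^i(\tA)$ is zero. As this is a finitely generated graded $R$-module,
it is itself zero. Now \eqref{t1.1} follows from Proposition~\ref{p2} and
Lemma~\ref{l1}.

The complex $\tA\circ E$ is free over $R$. Hence the differential graded
algebra $A\circ E$ is quasi-isomorphic to the algebra obtained from
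$\tA\circ E$ by adjoining exterior variables $\theta_1,\dots,\theta_r$
with $d\theta_i=x_i$. They have cohomological degree $-1$ and internal
degree $2$. The filtration by the degree in these variables gives a
multiplicative spectral sequence
\begin{equation}\label{eq8}
E^2=\Tor_*^R(\HH^*(\tA),\C)\ \Longrightarrow\ \HH^*(A).
\end{equation}
Completion does not change $\Tor(-,\C)$. So, by Proposition~\ref{p3}, the
second pages of \eqref{eq6} and \eqref{eq8} have the same finite
dimension, and so do their limits. As \eqref{eq6} degenerates, \eqref{eq8}
degenerates too. Finally, $\cZ$ is free over $\C[y]$, whence
\begin{displaymath}
\Tor_*^R(\HH^*(\tA),\C)=\Tor_*^R(\cZ/(y)\cZ,\C)=\Tor_*^S(\cZ,\C).
\end{displaymath}
This proves \eqref{t1.2}.
\end{proof}

For example, let $\mathfrak{g}=\mathfrak{sl}_2$. Then $\cZ$ is the direct
sum of $S$ and the ideal $(x,y)$. It has generators in bidegrees $(0,0)$,
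$(1,0)$ and $(0,1)$, and one relation in bidegree $(1,1)$. The
corresponding classes in $\HH^*(A)$ are the identity, the nilpotent
central element, the class of the deformation $\tA$ in $\HH^2(A)$, and
the grading derivation in $\HH^1(A)$.

The theorem reveals a symmetry which is not visible in the algebra $A$.

\begin{corollary}\label{c1}
The algebra $\HH^*(A)$ contains $\cZ/(x,y)\cZ$ as a subalgebra. The formula
\begin{displaymath}
((u,v)F)_w(x,y)=F_{u^{-1}wv}(v^{-1}x,u^{-1}y)
\end{displaymath}
induces an action of $W\times W$ on this subalgebra and on
$\operatorname{gr}\HH^*(A)$ by bigraded algebra automorphisms.
\end{corollary}

\begin{proof}
The first term of the filtration coming from \eqref{eq8} is
$\Tor_0^S(\cZ,\C)$. The formula permutes the congruences defining $\cZ$,
and it preserves the subalgebra $S$ and its ideal $(x,y)$.
\end{proof}

Now let $\mathfrak{g}=\mathfrak{sl}_n$. Let $\mathrm{Hilb}$ be the Hilbert
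scheme of $n$ points in $\C^2$ with center of mass zero, and
$\mathcal{I}\to\mathrm{Hilb}$ the corresponding isospectral Hilbert
scheme. By Haiman's theorem \cite{Ha} this map is finite and flat of
degree $n!$. The direct image $\mathcal{P}$ of the structure sheaf is the
Procesi bundle, which is a sheaf of $S$-algebras.

\begin{corollary}\label{c2}
Let $x$ act on $\mathcal{P}\otimes\mathcal{P}$ through the first factor and
$y$ through the second. Then, for $\mathfrak{sl}_n$,
\begin{displaymath}
\operatorname{gr}\HH^*(A)\cong
\Tor_*^S\big(\Gamma(\mathrm{Hilb},\mathcal{P}\otimes\mathcal{P}),\C\big).
\end{displaymath}
\end{corollary}

\begin{proof}
Sections of $\mathcal{P}\otimes\mathcal{P}$ are functions on
$\mathcal{I}\times_{\mathrm{Hilb}}\mathcal{I}$. They can be computed over
the open set of subschemes supported in at least $n-1$ points, whose
complement has codimension at least two. Over this set, $\mathcal{I}$ is
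the blow-up of the corresponding open part of $\h\times\h$ along the
disjoint subvarieties $\alpha(x)=\alpha(y)=0$. The fibre product is the
reduced union of the graphs of the elements $w\in W$. The graphs of $w$
and $ws_\alpha$ cross transversally along the exceptional divisor of
$\alpha$, and there are no other intersections. So a section is a tuple of
polynomials $F'_w\in S$ such that
$F'_w-F'_{ws_\alpha}\in(\alpha(x),\alpha(y))$. On the $w$-th graph the
variable $y$ of the second factor equals $wy$. The substitution
$F_w(x,y)=F'_w(x,w^{-1}y)$ therefore identifies this $S$-algebra with
$\cZ$, and Theorem~\ref{t1} applies.
\end{proof}

\end{document}
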